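# Steady planar Euler flows with a single eddy are circular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the steady solutions of the two-dimensional Euler equations that are locally circular. The setting is either a disk, or the whole plane with sublinear growth of the kinetic energy. A $C^1$ steady flow is locally circular if and only if no connected region of moving fluid contains two closed streamlines side by side. The growth condition is sharp. In particular, every finite-energy steady flow in the plane with connected stagnation set is circular, which settles a conjecture suggested by De Regibus, Esposito and Ruiz. We also prove in full the conjecture of Hamel and Nadirashvili on bounded flows in a punctured disk. The proofs apply the isoperimetric inequality to the level curves of the pressure.

## 1. Introduction

A *steady flow* in a domain $\Omega\subset\mathbb R^2$ is a $C^1$ solution of
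$$v\cdot\nabla v+\nabla P=0,\qquad \operatorname{div}v=0 .\tag{1}$$
We consider the plane, the unit disk $D$, and the punctured disk $D\setminus\{z\}$. In the last two cases we always assume that $v$ and $P$ are $C^1$ up to $\partial D$ and that $v\cdot x=0$ on $\partial D$.

The *stagnation set* is $S=\{x\in\Omega:v(x)=0\}$. The flow is *circular* about a point $c$ if
$$v(x)=V(|x-c|)\,\frac{(x-c)^\perp}{|x-c|},\qquad x^\perp=(-x_2,x_1).$$
The question is which conditions force a steady flow to be circular.

### Previous results

**The disk.** Hamel and Nadirashvili [11] proved symmetry for flows without stagnation points in annuli and, under a condition at the centre, in $D\setminus\{0\}$. Their Conjecture 1.12 states that if a bounded $C^2$ flow has no stagnation point in $\overline D\setminus\{z\}$, then $z=0$ and the flow is circular.

Wang and Zhan proved this for flows that are $C^2$ across $z$ [17], and later for flows with integrable vorticity [18]. In [18] they leave open whether the integrability assumption can be removed.

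**The plane.** The result of [11] for the punctured plane requires $\liminf_{|x|\to\infty}|v|>0$ and a radial velocity that is $o(1/|x|)$. Ruiz [15] treated compactly supported flows for which $\{v\ne0\}$ is an annular domain.

De Regibus, Esposito and Ruiz [3] studied flows with $v\in L^2(\mathbb R^2)$ and $S$ connected, and suggested the conjecture that all such flows are circular. They proved it when the vorticity has no local extrema outside some ball.

Symmetry is also known for classes of flows with vorticity of one sign [6, 8]. For annuli and periodic channels, Drivas and Nualart [4] proved symmetry when all streamlines are non-contractible loops. Non-circular finite-energy flows exist [5, 14], so some hypothesis is necessary.

### New results

A *component* of a flow is a connected component of $\Omega\setminus S$. A *closed streamline* is a nonconstant periodic orbit of $v$ in $\Omega$. Two Jordan curves are *nested* if one lies inside the other.

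A flow is *locally circular* if every component is an annulus $\{r_1<|x-c|<r_2\}$, with $0\le r_1<r_2\le\infty$, in which $v$ is circular about $c$. This is the natural notion of symmetry, because circular flows with disjoint supports can be superposed.

**Theorem A.** *Let $v$ be a steady flow in $D$, or a steady flow in $\mathbb R^2$ with*
$$\liminf_{R\to\infty}\frac1R\int_{B_R}|v|^2\,dx=0.\tag{2}$$
*Then $v$ is locally circular if and only if*

> **(N)** *any two closed streamlines in the same component are nested.*

Thus local symmetry can fail only when two eddies are joined by moving fluid. Nothing is assumed about the vorticity or about the regularity of $S$.

**Theorem B.** *Let $v$ be a steady flow in $D$, or a steady flow in $\mathbb R^2$ satisfying (2). If $S$ is connected, then $v$ is circular.*

This proves the conjecture from [3]. It also covers flows of infinite energy, such as those with $|v|=o(|x|^{-1/2})$.

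As a consequence, suppose that $f$ is any continuous function and $u\in C^2(\mathbb R^2)$ solves $\Delta u+f(u)=0$. If the critical set of $u$ is connected and $\nabla u$ satisfies (2), then $u$ is radial. Indeed, $\nabla^\perp u$ is a steady flow.

**Theorem C (the Hamel–Nadirashvili conjecture).** *Let $z\in D$, and let $v$ be a bounded steady flow in $D\setminus\{z\}$ with no stagnation point in $D\setminus\{z\}$. Then $z=0$ and $v$ is circular about $0$.*

Theorem C needs only $C^1$ regularity and allows stagnation points on the wall.

**Sharpness.** The shear flow $v=(x_2e^{-x_2^2},0)$ has connected stagnation set, no closed streamlines, and $\int_{B_R}|v|^2\le CR$. So (2) cannot be weakened to linear growth in Theorem A or B. A point vortex placed off-centre in $D$ shows that boundedness cannot be dropped from Theorem C.

### Method

The velocity turns monotonically along a level curve of the pressure. Under (N), it turns exactly once along each closed level curve. The isoperimetric inequality then gives a lower bound for the kinetic energy, with equality only for circles. An integral identity forces equality. In the disk this is the virial identity. In the plane it is the fact that the determinant of the stress tensor is a null Lagrangian, which produces the sharp condition (2).

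Combining the isoperimetric inequality with a Pohozaev identity is an idea of P.-L. Lions [13]; see also [12, 6]. There it is applied to the level curves of the stream function, and it requires vorticity of one sign.

The elliptic equation for the flow angle is central to [10]. Its relation (4) to the pressure, and the turning of the velocity along pressure levels, were used by Gui, Li, Xie and Xu [9] to study shear flows and total curvature. For determinants of divergence-free tensors in fluid mechanics, see Serre [16].

## 2. Preliminaries

We identify $\mathbb R^2$ with $\mathbb C$, and write $\operatorname{int}\Gamma$ for the bounded domain enclosed by a Jordan curve $\Gamma$.

In each of our settings $v=\nabla^\perp u$ for a single-valued $C^2$ function $u$. In the punctured disk this holds because the flux through $\partial D$ vanishes. When there is a wall we take $u=0$ on $\partial D$. Put
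$$\rho=|v|,\qquad H=P+\tfrac12\rho^2 .$$
By (1),
$$\nabla H=(\Delta u)\,\nabla u,\tag{3}$$
so $H$ is constant on streamlines.

Where $v\neq0$, write locally $v=\rho e^{i\theta}$. Using $\partial_1v_1=-\partial_2v_2$,
$$\rho^2\nabla\theta=v_1\nabla v_2-v_2\nabla v_1=(v\cdot\nabla v_2,\,-v\cdot\nabla v_1)=\nabla^\perp P.\tag{4}$$
Hence, in the weak sense,
$$\operatorname{div}(\rho^{-2}\nabla P)=0\quad\text{in }\Omega\setminus S.\tag{5}$$

Sard's theorem applies to $u$. It also applies to $P$. Indeed, $\Delta P=-\sum\partial_iv_j\,\partial_jv_i$ is continuous, so $P\in W^{2,4}_{\rm loc}$. The critical values of a $W^{2,4}_{\rm loc}$ function on a planar open set have measure zero [2, 7].

An *isobar* is a connected component $\gamma$ of a regular level set of $P$. Since $\nabla P=0$ wherever $v=0$, the velocity does not vanish on $\gamma$. Let $\nu=\nabla P/|\nabla P|$, and orient $\gamma$ by $\nu^\perp$. By (4),
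$$\frac{d\theta}{ds}=\frac{|\nabla P|}{\rho^2}>0\quad\text{along }\gamma .$$

For a compact isobar, let $L(\gamma)$ be its length and set
$$\Theta(\gamma)=\int_\gamma\frac{|\nabla P|}{\rho^2}\,ds,\qquad e(\gamma)=\int_\gamma\frac{\rho^2}{|\nabla P|}\,ds,\qquad \delta(\gamma)=e(\gamma)-\int_\gamma x\cdot\nu\,ds .$$
Thus $\Theta(\gamma)>0$ is the total turning of $v$ along $\gamma$. The Cauchy–Schwarz inequality gives
$$L^2\le\Theta\, e.\tag{6}$$
The same inequality holds for any measurable part of a regular level set.

**Lemma 1.** *Let $U$ be a component, $q\in\mathbb R$, and $w=(q-P)_+\mathbf 1_U$. Let $\eta$ be a compactly supported Lipschitz function. Suppose that $\eta w$ has compact support in $U$, and that $H\ge q$ on $U\cap\operatorname{supp}\eta$. Then*
$$\int_U\eta^2\rho^{-2}|\nabla w|^2\le\int_U\rho^2|\nabla\eta|^2 .$$

*Proof.* Testing (5) with $\eta^2w$ bounds the left side by $4\int_U\rho^{-2}w^2|\nabla\eta|^2$. On $U\cap\operatorname{supp}\eta$ we have $w\le H-P=\rho^2/2$. ∎

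## 3. The isoperimetric inequality for isobars

Call a component $U$ a *vortex* if its closed streamlines are pairwise nested and their union is dense in $U$. We first determine how $v$ winds in a vortex. The argument is in the spirit of Hopf's proof of the Umlaufsatz.

**Lemma 2.** *Let $U$ be a vortex. There are a point $z_U\notin U$ lying inside every closed streamline of $U$, a sign $\sigma=\pm1$, and a continuous function $\alpha:U\to\mathbb R$ such that*
$$n(x):=\sigma\frac{\nabla u(x)}{|\nabla u(x)|}=e^{i\alpha(x)}\frac{x-z_U}{|x-z_U|}.\tag{7}$$
*In the disk or punctured disk, let $a\in\partial D\cap\overline U$ with $v(a)\ne0$. Then $n(a)=a$, and $\alpha$ extends continuously to $a$ with the principal value $\alpha(a)=\operatorname{Arg}\frac{a}{a-z_U}\in(-\frac\pi2,\frac\pi2)$.*

*Proof.* Let $x_0$ be a point of $U$, or a wall point as in the statement. In the second case, extend $u$ to a $C^1$ function near $x_0$. Let $\xi$ be the linear coordinate along $v(x_0)$ that vanishes at $x_0$. Then $(\xi,u)$ is a chart near $x_0$. In this chart take a small box
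$$W=\{|\xi|<\varepsilon,\ |u-u(x_0)|<\varepsilon\}.$$
We have $W\cap\Omega\subset U$. At a wall point, $W\cap D$ is one half of the box.

*The sign and the centre.* A closed streamline $\Gamma$ that meets $W$ does so in exactly one arc $\{u=\text{const}\}$. One of the two remaining pieces of $W$ is inside $\Gamma$ and the other is outside.

Suppose that $\Gamma'\subset\operatorname{int}\Gamma$ also meets $W$. Then the inner side of $\Gamma$ faces $\Gamma'$, and the outer side of $\Gamma'$ faces $\Gamma$. By nestedness, there is therefore a single sign $\sigma$ for which $n$ is the outer normal of every closed streamline crossing $W$. By density, $\sigma$ is locally constant, hence constant on $U$. The wall is outside all closed streamlines, so $n(a)=a$.

The compact sets $\overline{\operatorname{int}\Gamma}$ are nested, so they have a common point $z_U$. By density, each closed streamline of $U$ has another one inside it. Hence $z_U\in\operatorname{int}\Gamma$ for every $\Gamma$.

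*The angle.* Let $x$ lie on a closed streamline $\Gamma_x\subset U$. On the simply connected set $\operatorname{int}\Gamma_x$, choose a continuous branch $\Lambda_x$ of $y\mapsto\arg(x-y)$. Define
$$\alpha(x)=\Lambda_x(x-tn(x))-\Lambda_x(z_U)\qquad(t>0\text{ small}).$$
This does not depend on the choices, and it satisfies (7). We must show that $\alpha$ extends continuously from this dense set.

Fix a point $x_1=x_0-t_1n(x_0)$ on a closed streamline $\Gamma_1$. Take $t_1>0$ so small that $B_{2t_1}(x_0)\subset W$ and that $n$ stays within angle $\pi/8$ of $n(x_0)$ on this ball. Fix a path $\beta$ from $z_U$ to $x_1$ in $\overline{\operatorname{int}\Gamma_1}$. Since $x_0$ is outside $\Gamma_1$, we have $x_0\notin\beta$. In particular $x_0\neq z_U$, which shows that $z_U\notin U$.

Let $x$ be close to $x_0$ and on a closed streamline. Then $\beta\subset\operatorname{int}\Gamma_x$. On the triangle with vertices $x$, $x_1$ and $x-tn(x)$, we have $\sigma u<\sigma u(x)$ except at $x$. So this triangle, with $x$ removed, also lies in $\operatorname{int}\Gamma_x$. Therefore
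$$\alpha(x)=\big[\text{change of }\arg(x-y)\text{ as $y$ runs along }\beta\big]+\operatorname{Arg}\frac{n(x)}{x-x_1}.$$
The right side is continuous in a full neighbourhood of $x_0$. This gives the extension.

If $x_0=a\in\partial D$, then $\operatorname{Re}\frac{a-y}{a}>0$ along $\beta\subset D$, and $a-x_1=t_1a$. The formula gives $\alpha(a)=\operatorname{Arg}\frac a{a-z_U}$. ∎

A *cross-cut* is a simple arc in $\overline D$ that meets $\partial D$ exactly at its two endpoints.

**Lemma 3.** *Let $U$ be a vortex.*

**(a)** *Let $\gamma\subset U$ be an isobar that is a Jordan curve. Then $\gamma$ surrounds $z_U$, $\nu$ is its outer normal, $\Theta(\gamma)=2\pi$, and*
$$\delta(\gamma)=e(\gamma)-2|\operatorname{int}\gamma|\ge0 .$$
*If $\delta(\gamma)=0$, then $\gamma$ is a circle and a streamline.*

**(b)** *In the disk or punctured disk, let $\gamma$ be an isobar that is a cross-cut with $\gamma\cap D\subset U$. Let $F$ be the part of $D\setminus\gamma$ into which $\nu$ points. Then $z_U\notin F$, the arc $\overline F\cap\partial D$ has length $\Theta(\gamma)$, and $\delta(\gamma)>0$.*

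*Proof.* (a) By (7), $\Theta(\gamma)$ is $2\pi$ times the winding number of $\gamma$ about $z_U$. This number is positive and $\gamma$ is a Jordan curve, so it equals $1$. Thus $\gamma$ surrounds $z_U$ counterclockwise, and $\nu$ points outward. By (6) and the isoperimetric inequality,
$$2\pi\, e(\gamma)\ge L(\gamma)^2\ge4\pi|\operatorname{int}\gamma|=2\pi\int_\gamma x\cdot\nu\,ds .$$
If equality holds, then $\gamma$ is a circle and $d\theta/ds$ is constant. So $v$ makes a constant angle with $\nu$. Since $\int_\gamma v\cdot\nu\,ds=0$, the velocity is tangent to $\gamma$.

(b) Suppose $\gamma$ runs from $a$ to $b$, and let $J$ be the counterclockwise arc of $\partial D$ from $b$ to $a$. Then $\gamma\cup J$ is the positively oriented boundary of $G=D\setminus\overline F$.

On $J$ set $n(x)=x$ and $\alpha(x)=\operatorname{Arg}\frac x{x-z_U}$. By Lemma 2, $n$ and $\alpha$ are continuous on $\partial G$ and satisfy (7) there. The total turning of $n$ along $\partial G$ is $\Theta(\gamma)+|J|>0$. As in (a), it follows that $z_U\in G$ and $\Theta(\gamma)+|J|=2\pi$.

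By Cauchy–Schwarz, and because $G$ is not a disk,
$$2\pi\big(e(\gamma)+|J|\big)\ge\big(L(\gamma)+|J|\big)^2>4\pi|G|=2\pi\Big(\int_\gamma x\cdot\nu\,ds+|J|\Big).$$
Hence $\delta(\gamma)>0$. ∎

**Lemma 4.** *Let $U$ be a vortex. Suppose that, for almost every $p$, each isobar at level $p$ that meets $U$ is a circle and a streamline. Then $U$ is an annulus, and $v$ is circular in $U$ about its centre.*

*Proof.* Call these circles *good*. Their union is dense in $U'=U\cap\{\nabla P\ne0\}$. The set $U'$ is nonempty by (4), since the direction of $v$ is not constant on a closed streamline.

On a good circle, $H$ and $P$ are constant, and hence so is $\rho$. By (1), its radius is $\rho^2/|\nabla P|$ and its centre is
$$Z(x)=x-\rho^2\frac{\nabla P}{|\nabla P|^2}.$$

We claim that $U'=U$. Otherwise there is a point $x\in U$ with $\nabla P(x)=0$ that is a limit of points on good circles. The radii of these circles tend to infinity, which is impossible in $D$. In the plane, the circles converge to a line through $x$ on which $v\equiv v(x)$. This line is a streamline in $U$. By density, $U$ has closed streamlines on both sides of it, and they are not nested. This proves the claim.

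By continuity, $v\cdot\nabla P=0$ in $U$. So (4) gives $\nabla u\cdot\nabla\theta=0$ and $v\cdot\nabla\theta\ne0$. Thus the orthogonal trajectories of the flow are straight segments, and near any $x\in U$ the streamline through $x$ crosses two nonparallel ones.

Every good circle passing close enough to $x$ crosses both segments orthogonally. Its centre is therefore the intersection of the two lines containing them. Since $Z$ is continuous, it is locally constant. Hence $Z\equiv c$ on $U$, and $c\notin U$.

The distances $|x-c|$, for $x\in U$, fill an interval $(r_1,r_2)$, in which the radii of good circles are dense. So the annulus $A=\{r_1<|x-c|<r_2\}$ lies in $\Omega$. In the punctured disk, note here that the puncture lies inside every closed streamline in the setting of Theorem C; see Section 5.

Each circle about $c$ in $A$ meets $U$, and $\rho$ is constant on each of its arcs in $U$. Such an arc cannot end at a stagnation point, so the whole circle lies in $U$. Thus $U=A$, and $v$ is circular there. ∎

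## 4. Proof of Theorem A in the disk

A locally circular flow clearly satisfies (N), both in the disk and in the plane. We prove the converse.

Every regular level set $\{u=c\}$ with $c\ne0$ is a union of closed streamlines. By Sard's theorem, these are dense in $D\setminus S$. So (N) implies that every component is a vortex.

Almost every $p$ is a regular value both of $P$ and of $P|_{\partial D}$. For such $p$, the set $\{P=p\}\subset\overline D$ is a finite union of Jordan curves and cross-cuts. Let $\mathcal D(p)$ be the sum of their values of $\delta$. By Lemma 3, $\mathcal D(p)\ge0$.

Equation (1) gives the virial identity
$$\operatorname{div}\big((x\cdot v)\,v\big)=\rho^2-x\cdot\nabla P .\tag{8}$$
Integrate over $D$. The boundary term vanishes, and the coarea formula gives
$$0=\int_{\{\nabla P=0\}}\rho^2\,dx+\int_{\mathbb R}\mathcal D(p)\,dp .\tag{9}$$
Hence $\mathcal D(p)=0$ for almost every $p$. By Lemma 3, all isobars at these levels are circles and streamlines. Lemma 4 completes the proof. ∎

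## 5. Proof of Theorem C

Here $U=D\setminus\{z\}$ is the only component. Since $v$ is bounded, $u$ extends continuously to $z$. It has no critical point in $U$, so after changing the sign of $v$ we may assume that $u(z)<u<0$ in $U$.

For $c\in(u(z),0)$, the set $\Gamma_c=\{u=c\}$ is a finite union of closed streamlines. Every closed streamline surrounds $z$, since otherwise $u$ would have a critical point inside it. There is only one at each level, since otherwise $u$ would have a critical point between two of them. Thus $U$ is a vortex and $z_U=z$.

**Step 1: $P$ has a limit $P_0\in[-\infty,\infty]$ at $z$.**

By (5), $P$ satisfies the maximum and minimum principles on open sets compactly contained in $U$. So if $\max_{\Gamma_c}P\le t$ along a sequence $c\downarrow u(z)$, then $P\le t$ near $z$. It follows that
$$\lim_{c\downarrow u(z)}\max_{\Gamma_c}P=\limsup_{x\to z}P .$$
In the same way, as $r\to0$, the maximum and minimum of $P$ on $\partial B_r(z)$ tend to $\limsup_{x\to z}P$ and $\liminf_{x\to z}P$.

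Suppose that $\liminf_{x\to z}P<p<q<\limsup_{x\to z}P$. On $\Gamma_c$ we have $H\ge\max_{\Gamma_c}P$. Hence there is $r_0>0$, with $\overline{B_{2r_0}(z)}\subset D$, such that:

- $H\ge q$ for $0<|x-z|\le2r_0$;
- $w=(q-P)_+$ has oscillation at least $q-p$ on $\partial B_r(z)$ for every $r<r_0$.

Apply Lemma 1 with a cutoff $\eta$ equal to $1$ for $2\varepsilon<|x-z|<r_0$ and supported in $\varepsilon\le|x-z|\le2r_0$. We can choose it with $\int|\nabla\eta|^2\le C$ uniformly in $\varepsilon$. Letting $\varepsilon\to0$ gives
$$\int_{B_{r_0}(z)}|\nabla w|^2\le C\|v\|_\infty^4 .$$
On the other hand, $\int_{\partial B_r(z)}|\nabla w|^2ds\ge(q-p)^2/(2\pi r)$ for almost every $r<r_0$. This is not integrable at $r=0$, a contradiction.

**Step 2: the length of the level sets.**

Let $p\neq P_0$ be a regular value of $P$ and of $P|_{\partial D}$. By Step 1, $\{P=p\}$ stays away from $z$. So it is a finite union of Jordan curves and cross-cuts $\gamma_i$. Let $\ell(p)$ be its total length, and define $\mathcal D(p)\ge0$ as before.

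By Lemma 3, along $\gamma_i$ the vector $\nu$ points into the part $F_i$ of $D\setminus\gamma_i$ that does not contain $z$. The function
$$\mathbf 1_{\{P>p\}}-\sum_i\mathbf 1_{F_i}$$
has no jump across any $\gamma_i$, so it is constant off these curves. Its value near $z$ is $1$ if $P_0>p$, and $0$ if $P_0<p$.

If the level set is nonempty, it follows that $P_0<p$ and that the $F_i$ are pairwise disjoint. Since $P$ is not constant, we conclude in particular that $P_0\neq+\infty$.

In both cases of Lemma 3, $\Theta(\gamma_i)$ is the length of $\overline{F_i}\cap\partial D$. Hence $\sum_i\Theta(\gamma_i)\le2\pi$. By (6) and the coarea formula,
$$\int_{\mathbb R}\ell(p)^2\,dp\le2\pi\int_D\rho^2<\infty .\tag{10}$$

**Step 3: conclusion.**

Suppose first that $P_0$ is finite. Then $P$ is bounded, and (10) gives $\int_D|\nabla P|=\int\ell(p)\,dp<\infty$. Integrate (8) over $D\setminus B_\varepsilon(z)$. The boundary term is $O(\varepsilon)$, so (9) holds.

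Suppose next that $P_0=-\infty$. By (10), there are levels $p_j\to-\infty$ as in Step 2 with $\ell(p_j)\to0$. Integrating (8) over $\{P>p_j\}$ gives
$$\int_{p_j}^\infty\mathcal D(p)\,dp\le\|v\|_\infty^2\,\ell(p_j)\longrightarrow0 .$$

In both cases $\mathcal D=0$ almost everywhere. By Lemmas 3 and 4, $D\setminus\{z\}$ is an annulus in which $v$ is circular. Hence $z=0$. ∎

## 6. Proof of Theorem A in the plane

Assume (2) and (N). Choose $R_k\to\infty$ such that
$$E_k:=\int_{B_{4R_k}}\rho^2=o(R_k).$$

### Step 1: a weak estimate for the pressure

There are constants $c_k$ such that
$$\big|\{x\in B_{R_k}:|P-c_k|>t\}\big|\le CE_k/t\qquad\text{for all }t>0.\tag{11}$$

To prove this, rescale so that $R_k=1$. Let $Q=(v\otimes v)\mathbf 1_{B_4}$ and $P_1=\sum\mathcal R_i\mathcal R_jQ_{ij}$, where $\mathcal R_i$ are the Riesz transforms. The Calderón–Zygmund theorem gives $|\{|P_1|>t\}|\le C\|Q\|_1/t$.

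The function $h=P-P_1$ is harmonic in $B_4$. Let $\varphi$ be a radial mollifier supported in $B_1$. Since $\nabla P=-\operatorname{div}Q$ in $B_4$, the mean value property gives, in $B_1$,
$$\partial_lh=-\sum_jQ_{lj}*\partial_j\varphi-\sum_{i,j}Q_{ij}*\mathcal R_i\mathcal R_j\partial_l\varphi .$$
The kernels on the right are bounded, so $|h-h(0)|\le C\|Q\|_1$ in $B_1$. This proves (11) with $c_k=h(0)$.

### Step 2: every component is a vortex

Let $U$ be a component. By (N) and Sard's theorem, it suffices to show that $U$ contains no noncompact connected component $\Gamma$ of a regular level set of $u$.

Such a $\Gamma$ would be a properly embedded line, dividing the plane into two domains. Closed streamlines on opposite sides of $\Gamma$ are not nested. So one side, which we call $G$, contains no closed streamline of $U$.

*We claim that $c_k\to H(x)$ for every $x\in U\cap G$.* Fix $\varepsilon>0$ and let $O=\{|H-H(x)|<\varepsilon\}$. Take a small ball about $x$ contained in $O\cap U\cap G$. Its image under $u$ is a nondegenerate interval $I$.

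For each regular value $c\in I$, a streamline at level $c$ passes through this ball. It is not closed, so it is unbounded. By (3) it lies in $O$. For large $k$, uniformly in $c$, its length in $B_{R_k}$ is at least $R_k/2$. By the coarea formula,
$$\int_{O\cap B_{R_k}}\rho\ge|I|R_k/2 .$$
The region where $\rho^2>\varepsilon$ contributes at most $E_k/\sqrt\varepsilon=o(R_k)$. Thus, for large $k$,
$$\big|O\cap B_{R_k}\cap\{\rho^2\le\varepsilon\}\big|\ge\frac{|I|R_k}{4\sqrt\varepsilon}.$$
By (11), this set contains a point where $|P-c_k|\le\varepsilon$. Hence $|H(x)-c_k|\le3\varepsilon$ for large $k$, which proves the claim.

So $H$ is constant on $U\cap G$, and $\Delta u=0$ there by (3). The function $(v_1-iv_2)\mathbf 1_U$ is continuous on $G$ and holomorphic where it is nonzero. By Radó's theorem, any such function is holomorphic on $G$. It is not identically zero, because $U$ is a neighbourhood of $\Gamma=\partial G$. Therefore $U\cap G$ is dense in $G$, and $u$ is harmonic in all of $G$.

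We finish with Carleman's growth argument. Let $\psi=u-u|_\Gamma$ and $g(r)=\int_{G\cap B_r}|\nabla\psi|^2$. Every large circle $\partial B_r$ meets $\Gamma$, where $\psi$ vanishes. In $L^2(G\cap\partial B_r)$, Wirtinger's inequality therefore gives $\|\psi\|\le2r\|\partial_s\psi\|$. For almost every large $r$,
$$g(r)=\int_{G\cap\partial B_r}\psi\,\partial_r\psi\,ds\le2r\|\partial_s\psi\|\,\|\partial_r\psi\|\le r\,g'(r).$$
So $g(r)/r$ is positive and nondecreasing for large $r$. This contradicts (2).

### Step 3: a maximum principle across the stagnation set

For every nonempty bounded open set $O$,
$$\max_{\overline O}P=\max_{\partial O}P.\tag{12}$$
Otherwise, for some regular value $p$, the set $\{P>p\}\cap O$ is nonempty and compactly contained in $O$. Its boundary is a finite union of Jordan isobars. On an outermost one, $\nabla P$ points inward. This contradicts Step 2 and Lemma 3(a).

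### Step 4: all isobars are compact

Suppose that $\gamma$ is an unbounded isobar at level $p$, lying in a component $U$. By density, some closed streamline $\Gamma_0\subset U$ passes through a point where $P=p'>p$. Put $K=\overline{\operatorname{int}\Gamma_0}$.

Any closed streamline $\Gamma\subset U\setminus K$ surrounds $K$. By (12), $H|_\Gamma\ge\max_\Gamma P\ge p'$. By density, $H\ge p'$ on all of $U\setminus K$.

Fix $q\in(p,p')$ and let $w=(q-P)_+\mathbf 1_U$. At points outside $K$ where $w>0$,
$$\rho^2/2=H-P\ge w+(p'-q).$$
So, outside $K$, the support of $w$ does not meet $\partial U$, and $w$ is locally Lipschitz.

Let $A_k=B_{2R_k}\setminus B_{R_k}$, with $k$ large. Apply Lemma 1 with a cutoff equal to $1$ on $A_k$ and supported in $B_{4R_k}\setminus B_{R_k/2}$. We obtain
$$\int_{A_k}|\nabla w|\le E_k^{1/2}\Big(\int_{A_k\cap U}\rho^{-2}|\nabla w|^2\Big)^{1/2}\le\frac{CE_k}{R_k}.$$

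Each circle $\partial B_r\subset A_k$ meets $\gamma$, where $w=q-p$. Hence, for almost every such $r$,
$$q-p\le\int_{\partial B_r}\Big(|\nabla w|+\frac w{2\pi r}\Big)ds .$$
Integrate in $r$ and use $w\le\rho^2/2$. This gives $(q-p)R_k\le CE_k/R_k$, which is false for large $k$.

### Step 5: isolating one component

Fix a component $U$, and translate so that $z_U=0$.

If a continuous Sobolev function $f$ vanishes on $\partial U$, then $f\mathbf 1_U$ is a Sobolev function with gradient $\mathbf 1_U\nabla f$. This follows by approximating $f$ with $(|f|-\varepsilon)_+\operatorname{sgn}f$. Apply it to $v$ and $\nabla P$, which both vanish on $\partial U$.

It follows that $\mathbf 1_U\nabla P$ is curl-free. So it equals $\nabla\tilde P$ for some $\tilde P\in C^1\cap W^{2,4}_{\rm loc}$, and we may take $\tilde P=P$ on $U$. With $\tilde v=v\mathbf 1_U$, we have
$$\operatorname{div}\big(\tilde v\otimes\tilde v+\tilde P\,\mathrm{Id}\big)=0\quad\text{in }\mathbb R^2.\tag{13}$$

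Let $p_-=\inf\tilde P$ and $p_+=\sup\tilde P$. Call $p\in(p_-,p_+)$ *admissible* if it is a regular value of both $P$ and $\tilde P$. Almost every $p\in(p_-,p_+)$ is admissible.

For admissible $p$, the set $\{\tilde P=p\}$ equals $\{P=p\}\cap U$. By Step 4 and Lemma 3(a), it consists of Jordan curves around $0$ on which $\nabla P$ points outward. Two such curves would be nested, with $P>p$ just outside the inner one, which contradicts (12). So there is exactly one curve $\gamma_p$, and
$$\{\tilde P<p\}=\operatorname{int}\gamma_p\ni0 .\tag{14}$$

### Step 6: the determinant identity

Choose $r\in(R_k,2R_k)$ with $\int_{\partial B_r}\rho^2\,ds\le E_k/R_k$. Let $m$ and $M$ be the minimum and maximum of $\tilde P$ on $\partial B_r$. By (14), for admissible $p$:

- if $p<m$, then $\gamma_p\subset B_r$;
- if $p>M$, then $B_r\subset\operatorname{int}\gamma_p$;
- if $m<p<M$, then $\gamma_p$ surrounds $0$ and meets $\partial B_r$.

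The second statement implies that $\tilde P\le M$ in $B_r$.

In the third case, $\gamma_p\cap B_{2r}$ has length at least $r$. Since $\Theta(\gamma_p)=2\pi$, inequality (6) gives
$$r^2\le2\pi\int_{\gamma_p\cap B_{2r}}\frac{\rho^2}{|\nabla P|}\,ds .$$
Integrating over $p\in(m,M)$, we get
$$M-m\le2\pi E_k/r^2.\tag{15}$$

Now set
$$T=\tilde v\otimes\tilde v+(\tilde P-M)\,\mathrm{Id},\qquad\text{so that}\qquad-\det T=(M-\tilde P)|\tilde v|^2-(M-\tilde P)^2 .$$
By (13), the rows of $T$ are $\nabla^\perp Y_1$ and $\nabla^\perp Y_2$ for some $C^1$ functions $Y_1,Y_2$. We may assume that $Y_1$ vanishes at a point of $\partial B_r$. On this circle, $|T|\le\rho^2+M-m$. By Stokes' theorem, the choice of $r$, and (15),
$$\Big|\int_{B_r}\det T\,\Big|=\Big|\int_{\partial B_r}Y_1\,dY_2\Big|\le\Big(\int_{\partial B_r}|T|\,ds\Big)^2\le C\Big(\frac{E_k}{R_k}\Big)^2.\tag{16}$$

We estimate the two terms of $-\det T$ separately. Since $\tilde P\le M$ in $B_r$, the coarea formula gives
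$$\int_{B_r}(M-\tilde P)|\tilde v|^2\ge\int_{p_-}^m(M-p)\,e(\gamma_p)\,dp .$$
The layer-cake formula gives
$$\begin{aligned}\int_{B_r}(M-\tilde P)^2&=\int_{p_-}^M2(M-p)\,\big|\{\tilde P<p\}\cap B_r\big|\,dp\\&\le\int_{p_-}^m2(M-p)\,|\operatorname{int}\gamma_p|\,dp+\pi r^2(M-m)^2 .\end{aligned}$$
Subtracting, and using (15) and (16), we obtain
$$\int_{p_-}^m(M-p)\,\delta(\gamma_p)\,dp\le C\Big(\frac{E_k}{R_k}\Big)^2.\tag{17}$$

Fix an admissible level $q$. For large $k$ we have $\gamma_q\subset B_r$, and so $q<m\le M$. Since $\delta\ge0$, letting $k\to\infty$ in (17) gives
$$\int_{p_-}^q(q-p)\,\delta(\gamma_p)\,dp=0 .$$
As $q$ was arbitrary, $\delta(\gamma_p)=0$ for almost every $p\in(p_-,p_+)$. By Lemmas 3(a) and 4, $U$ is an annulus in which $v$ is circular. Since $U$ was an arbitrary component, Theorem A is proved. ∎

## 7. Proof of Theorem B

Every closed streamline encloses an extremum of $u$, and hence a point of $S$. Since $S$ is connected, the streamline encloses all of $S$. So any two closed streamlines are nested, and $v$ is locally circular by Theorem A.

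We may assume that $v\not\equiv0$. Let $U=\{r_1<|x-c|<r_2\}$ be a component. Its inner boundary lies in $S$. If its outer boundary met $\Omega$, then $U$ would separate two points of $S$.

Hence $r_2=\infty$ in the plane, and $B_{r_2}(c)=D$ in the disk. Any two such annuli intersect, so $U$ is the only component. Therefore $v=0$ for $|x-c|\le r_1$, and $v$ is circular about $c$. ∎

**Remark.** Linear energy growth is too much even when $S$ is a single point, as the saddle solution of the Allen–Cahn equation [1] shows. We do not know whether (2) can be relaxed if all streamlines are assumed to be closed and nested. The elliptical flow $v=(-2x_2,x_1)$ shows that some growth condition would still be needed.
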